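# Boundaries and Asymptotic Cones of Euclidean Buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** An irreducible simplicial Euclidean building of dimension at least two is determined by its building at infinity, viewed as an abstract simplicial complex. This proves a conjecture of Kramer and Weiss. In the locally finite case, the special vertices correspond to the finite thick quotients of the building at infinity. We deduce that the topology of a single asymptotic cone determines a cocompact building. It also singles out the uniform lattices of that building among all finitely presented groups, and in dimension two among all finitely generated groups.

---

We prove rigidity theorems for two weak invariants of a Euclidean building: its boundary without the topology, and an asymptotic cone without the metric. Throughout, a *Euclidean building* $X$ is irreducible of dimension $n\ge2$, carries its complete apartment system, and has a thick spherical building $\partial X$ at infinity. Then $X$ is a Euclidean cone, a thick simplicial building, or nondiscrete [KW, 4.21]. *Locally finite* buildings are understood to be simplicial. No Moufang condition is assumed, so the exotic buildings of dimension two are included.

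**Theorem I** *Let $X_1$ and $X_2$ be Euclidean buildings of the same spherical type, where $X_1$ is not a cone and $X_2$ is simplicial. Let $\varphi:\partial X_1\to\partial X_2$ be an injective type-preserving simplicial map. Then either $\varphi$ is induced by a unique homothetic embedding $X_1\to X_2$, or all apartments in its image pass through one point of $X_2$. Every isomorphism $\partial X_1\to\partial X_2$ is induced by a unique homothety of $X_1$ onto $X_2$.*

We prove this in 3.4. The last assertion settles Conjecture 4.29 of Kramer and Weiss [KW]. It was known for Moufang boundaries [We, 27.6] and, by work of Struyve [St1], for locally finite buildings. Earlier extension theorems require $\varphi$ to preserve the panel trees [Ti2] or the cone topology [Le]. The second alternative does occur, for instance for the field extension $\mathbb Q_p\subseteq\mathbb Q_p((t))$.

**Theorem II** *Let $X$ be locally finite. Up to isomorphism, the epimorphisms from $\partial X$ onto finite thick buildings are exactly the projections to the residues at the special vertices of $X$.*

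A more general version is 4.4. For Moufang buildings, epimorphisms have been studied by means of valuations in [St2].

The next two theorems concern asymptotic cones with constant base points. The ultrafilters and scaling factors on the two sides may be unrelated.

**Theorem III** *Let $X_1$ and $X_2$ be locally finite. Suppose that some asymptotic cone of $X_1$ is homeomorphic to some asymptotic cone of $X_2$. Then every ball in either building is isomorphic to a ball in the other. If one of the buildings has a cocompact automorphism group, then $X_1\cong X_2$.*

**Theorem IV** *Let $X$ be locally finite, and let $\Gamma$ be a finitely generated group. Suppose that some asymptotic cone of $\Gamma$ is homeomorphic to some asymptotic cone of $X$. If $\Gamma$ is finitely presented, or if $\dim X=2$, then $\Gamma$ acts properly and cocompactly on $X$.*

These are 5.6 and 6.6. Under the stronger hypothesis that there is a quasi-isometry, the conclusions follow from the work of Kleiner and Leeb [KL] and from [KW]. Here we are given no map between the spaces, and information about only one sequence of scales.

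Kramer and Tent [KT] recover a real simple Lie group of higher rank from one asymptotic cone, using the field that coordinatizes the cone. Exotic buildings have no such field, and Theorem II takes its place. Theorem IV is a higher rank counterpart of the theorem of Kapovich and Kleiner that a finitely presented group is hyperbolic if one of its cones is a tree [OOS, Appendix]. That theorem fails for finitely generated groups [OOS]. In dimension two we dispense with finite presentability by using the normal subgroup theorem of Lécureux and Witzel [LW].

**Outline of the paper** The first section treats morphisms of spherical buildings and defines a multiplication on a panel. In the second section we show that this multiplication is continuous and that the panel tree provides a valuation for it. The third section derives Theorem I by an automatic continuity argument. In the fourth section we determine the finite quotients of $\partial X$ and of its ultrapowers, by comparing fixed points of projectivities. The fifth section uses these quotients to recover the simplicial structure hidden inside a point of an asymptotic cone. In the last section we show that this structure is definable in $\Gamma$, which gives Theorem IV.

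## 1 Morphisms of spherical buildings

We use the terminology of [KW]. Standard facts about buildings can be found in [AB].

**1.1 Morphisms** All spherical buildings have a fixed irreducible type $(W,I)$ of rank $n\geq 2$. They need not be thick. A *morphism* is a type-preserving simplicial map. An arbitrary isomorphism becomes type-preserving after relabeling the types, and we do this without comment. An *epimorphism* is a surjective morphism; it is surjective on every panel [KW, 3.7].

We write $\operatorname{Res}(a)$ for the set of chambers containing a panel $a$. If $b$ is opposite $a$, the *perspectivity* $[b;a]$ sends $c\in\operatorname{Res}(a)$ to the only chamber in $\operatorname{Res}(b)$ that is not opposite $c$. *Projectivities* are composites of perspectivities.

A morphism $\psi$ does not increase gallery distances, and nonstammering galleries of reduced type are minimal. This gives the first two facts below. The third follows from surjectivity on panels.

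**(M1)** If $\psi a$ and $\psi b$ are opposite panels, then so are $a$ and $b$, and $\psi\circ[b;a]=[\psi b;\psi a]\circ\psi$.

**(M2)** If $\psi$ is injective on every panel, then $\psi$ is injective.

**(M3)** Let $\sigma$ be an epimorphism such that $\sigma c=\sigma d$ implies $\psi c=\psi d$ for all chambers $c,d$. Then $\psi=\bar\psi\circ\sigma$ for a morphism $\bar\psi$. We say that $\psi$ *factors through* $\sigma$.

**1.2 Regular apartments** An apartment $\Sigma$ is *$\psi$-regular* if $\psi$ is injective on $\Sigma$. Equivalently, some two opposite chambers of $\Sigma$ have opposite images.

Suppose that $\psi$ is an epimorphism. Then every apartment of the target is the image of a regular one. If $\psi a,\psi b$ are opposite panels and $c,d\in\operatorname{Res}(a)$ have distinct images, then $c$ and $[b;a]d$ span a regular apartment containing $c$, $d$ and $b$.

A panel $e$ of an apartment $\Sigma$ lies in a unique wall. Let $s_e$ be the reflection of $\Sigma$ in this wall, let $\pm\alpha$ be the two roots it bounds, and put
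$$\Omega_e=\operatorname{Res}(e)-\Sigma .$$
Each $z\in\Omega_e$ lies in a unique root $\alpha_z$ with the same wall. Both $\alpha\cup\alpha_z$ and $-\alpha\cup\alpha_z$ are apartments.

**(M4)** If $\Sigma$ is regular, $c$ is the chamber of $\alpha$ on $e$, and $\psi z\ne\psi c$, then $\alpha\cup\alpha_z$ is regular.

Indeed, this apartment is spanned by $z$ and $[e';e]c$, where $e'\in\Sigma$ is opposite $e$.

**1.3 Lemma** *Any two $\psi$-regular apartments $\Sigma,\Sigma'$ are joined by a sequence of $\psi$-regular apartments in which consecutive members have a root in common.*

*Proof.* Let $z$ be adjacent to a chamber of $\Sigma$. One of the two chambers of $\Sigma$ on the common panel has an image different from $\psi z$. By (M4) we can pass to a regular apartment containing $z$. Hence we may assume that $\Sigma$ contains a chamber $c_0$ of $\Sigma'$.

Let $c_0,\dots,c_k$ be a minimal gallery in $\Sigma'$ ending at the chamber opposite $c_0$. Suppose that a regular apartment contains $c_0,\dots,c_i$. Let $\alpha$ be its root which contains $c_i$ and whose wall contains $c_i\cap c_{i+1}$. Then $\alpha$ contains $c_0,\dots,c_i$. By (M4), the apartment containing $\alpha$ and $c_{i+1}$ is regular. After $k$ steps we reach $\Sigma'$. $\Box$

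**1.4 Reflections** Let $a,e$ be panels of $\Sigma$ in different walls, say $a\in\alpha$, and let $z\in\Omega_e$. Let $b_z$ be the panel opposite $a$ in $\alpha\cup\alpha_z$. It is opposite $s_ea$ in $-\alpha\cup\alpha_z$. We put
$$m_z=[s_ea;b_z]\circ[b_z;a]:\operatorname{Res}(a)\to\operatorname{Res}(s_ea).$$
Computing in these two apartments, one sees that $m_z$ agrees with $s_e$ on the two chambers of $\Sigma$ containing $a$. Hence $m_z(\Omega_a)=\Omega_{s_ea}$. If $\Sigma$ is $\psi$-regular and $\psi z\notin\psi\Sigma$, then (M1) and (M4) give
$$\psi\circ m_z=m_{\psi z}\circ\psi .$$

**1.5 Multiplication** Let $0$ be a chamber of $\Sigma$. Let $a,e$ be panels of $0$ whose types are joined in the Coxeter diagram, with label $m\ge3$. Put $\infty=s_a0$, and choose $1\in\Omega_a$ and $1'\in\Omega_e$. For $y\in\Omega_a$ we define
$$y'=m_1^{-1}m_y(1')\in\Omega_e\qquad\text{and}\qquad g_y=m_{1'}^{-1}m_{y'} .$$
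Then $g_y$ is a projectivity of $\operatorname{Res}(a)$ fixing $0$ and $\infty$, and $g_1=\mathrm{id}$. For $x,y\in\Omega_a$ we put $x\cdot y=g_y(x)$, so that $x\cdot1=x$. Operations of this kind are familiar from the coordinatization of generalized polygons [GV].

The next lemma is Knarr's transitivity argument [Kn], [KW, 3.14], adapted to an epimorphism.

**1.6 Lemma** *Let $\psi$ be an epimorphism onto a thick building and let $a$ be a panel. Let $H$ be the group of those projectivities $h$ of $\operatorname{Res}(a)$ for which $\psi h=\bar h\psi$ holds for some permutation $\bar h$ of $\operatorname{Res}(\psi a)$. If $c,d,d'\in\operatorname{Res}(a)$ have distinct images, then some $h\in H$ fixes $c$ and sends $d$ to $d'$.*

*Proof.* Choose a regular apartment $\Sigma$ containing $c$ and $d$, and let $\alpha$ be its root containing $c$ but not $d$. By (M4), $\Sigma'=\alpha\cup\alpha_{d'}$ is regular. Let $e$ be a panel of $c$ whose type is joined to that of $a$. The gallery $d,c,s_ec,s_ed$ has reduced type, so its last three chambers lie in $\alpha$. The corresponding gallery in $\Sigma'$, starting at $d'$, therefore has the same last three chambers.

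Choose $z\in\operatorname{Res}(e)$ with $\psi z\notin\psi\Sigma$. Form $m_z$ on $\operatorname{Res}(a)$ in $\Sigma$, and the analogous map $m'_z$ in $\Sigma'$. By 1.4, $h=(m_z')^{-1}m_z$ has the required properties. $\Box$

## 2 Panel trees

**2.1 Residues and trees** Let $X$ be a Euclidean building. For $x\in X$ we have the residue $X_x$ and the canonical epimorphism $\pi_x:\partial X\to X_x$. The point $x$ is *thick* if $X_x$ is thick. A *direction* at a point $t$ of a tree $T$ is the set of ends of a component of $T-\{t\}$. We use the following facts; see [Ti2], [Pa] and [KW, 4.14–4.26].

**(P1)** For every panel $a$ of $\partial X$ there is a leafless tree $T_a$ whose set of ends is $\operatorname{Res}(a)$, and a $1$-Lipschitz map $p_a:X\to T_a$. If $A$ is an affine apartment with $a\in\partial A$, then $p_a$ maps $A$ onto the line joining the two chambers of $\partial A$ on $a$. On $A$ it is the orthogonal projection along the walls parallel to $a$.

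**(P2)** If $a,b$ are opposite, the union $X(a,b)$ of the affine apartments whose boundaries contain $a$ and $b$ splits as $T_a\times\mathbb R^{n-1}$, with first projection $p_a$. The perspectivity $[b;a]$ is induced by the isometry $p_a(x)\mapsto p_b(x)$, for $x\in X(a,b)$.

**(P3)** The apartment $\partial A$ is $\pi_x$-regular if and only if $x\in A$. Two chambers on $a$ have the same image under $\pi_x$ if and only if they lie in the same direction at $p_a(x)$.

**(P4)** The central rays of two $x$-based Weyl chambers with different germs form an angle of at least $\theta_0$, where $\theta_0>0$ depends only on $W$.

**(P5)** If $X$ is not a cone, its thick points are cobounded in every apartment. Suppose that $X$ is simplicial. Then the thick points are the special vertices, and every vertex is the intersection of the apartments containing it. The tree $T_a$ is simplicial, with edges of equal length and valences at least $3$. Each of its vertices is the image of a thick point.

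Three distinct ends of a tree have a *median*, the center of the tripod they span. Let $\Sigma=\partial A$, let $a\in\Sigma$ be a panel, and let $y\in\Omega_a$. We denote by $M_y\subseteq A$ the wall that projects to the median of $y$ and the two chambers of $\Sigma$ on $a$. It is the intersection of the three affine apartments made from the roots $\alpha,-\alpha,\alpha_y$. Every wall of $A$ through a thick point has this form. Let $r_y$ be the reflection of $A$ in $M_y$.

The following is a precise form of [KW, 4.19].

**2.2 Lemma** *In the situation of 1.4, the tree isometry inducing $m_z$ sends $p_a(x)$ to $p_{s_ea}(r_zx)$ for all $x\in A$. In particular, $M_{m_z(y)}=r_z(M_y)$ for all $y\in\Omega_a$.*

*Proof.* The wall $M_z$ lies in $X(a,b_z)\cap X(b_z,s_ea)$. So the claim holds for $x\in M_z$, by (P2). Both sides are constant on the walls of $A$ parallel to $a$, and each of these walls meets $M_z$. $\Box$

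In the situation of 1.5, let $\nu(y)$ be the signed distance from $M_1$ to $M_y$, counted positively toward the chamber $0$. Define $\nu'$ on $\Omega_e$ in the same way, starting from $M_{1'}$. Put $\kappa=4\cos^2(\pi/m)>0$.

**2.3 Lemma** *We have $\nu'(y')=\sqrt\kappa\,\nu(y)$. The projectivity $g_y$ translates the line joining $\infty$ and $0$ by $\kappa\nu(y)$ toward $0$. Hence*
$$\nu(x\cdot y)=\nu(x)+\kappa\,\nu(y).$$

*Proof.* Let $u,u'$ be the unit normals of $M_1,M_{1'}$ pointing toward $0$. Then $-2\langle u,u'\rangle=\sqrt\kappa$. The map $r_1r_y$ is the translation by $-2\nu(y)u$, so 2.2 gives the first formula. Likewise, $r_{1'}r_{y'}$ is the translation by $-2\nu'(y')u'$. Its component along $u$ is $\sqrt\kappa\,\nu'(y')$. $\Box$

We give $\operatorname{Res}(a)$ a visual metric of the tree $T_a$. This metric is complete, because a Cauchy sequence of ends determines a ray. Thus the open subset $\Omega_a$ is completely metrizable. Directions are open, and projectivities are homeomorphisms.

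**2.4 Lemma** *The multiplication on $\Omega_a$ is continuous.*

*Proof.* It suffices to show that $(z,y)\mapsto m_z(y)$ is continuous in the situation of 1.4. Fix $z$ and $y$, put $a'=s_ea$, and choose $o\in M_z$. Let $Q$ be the $o$-based Weyl chamber representing $[b_z;a]y$. By (P2), $Q$ lies in $X(a,b_z)\cap X(b_z,a')$, and $p_{a'}(Q)$ is a ray to the end $m_z(y)$. By (P3), the fibers through $m_z(y)$ of the maps $\pi_x$, with $x\in Q$, form a neighborhood basis of $m_z(y)$ in $\operatorname{Res}(a')$.

Fix $x\in Q$. Then $\pi_xb_z$ is opposite both $\pi_xa$ and $\pi_xa'$. By (M1), we have $\pi_xm_{\tilde z}(\tilde y)=\pi_xm_z(y)$ whenever
$$\pi_x\tilde y=\pi_xy\qquad\text{and}\qquad\pi_xb_{\tilde z}=\pi_xb_z .$$
The first condition holds for $\tilde y$ near $y$.

For the second, let $c_{\tilde z}\supseteq b_{\tilde z}$ and $c_z\supseteq b_z$ be corresponding chambers of $\alpha_{\tilde z}$ and $\alpha_z$. As $\tilde z\to z$, the half spaces belonging to these roots agree on larger and larger balls around $o$. So the $o$-based central rays of $c_{\tilde z}$ and $c_z$ share longer and longer initial segments. By convexity of the metric, the angle between the $x$-based central rays tends to zero. By (P4), $\pi_xc_{\tilde z}=\pi_xc_z$ for $\tilde z$ near $z$. $\Box$

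## 3 Maps between boundaries

We begin with a nonassociative version of an argument of Dudley [Du].

**3.1 Lemma** *Let $\Omega$ be a completely metrizable space with a continuous binary operation and an element $1$ such that $x\cdot1=x$ for all $x$. Let $\nu$ be a map from $\Omega$ to a discrete subgroup of $\mathbb R$ such that $\nu(x\cdot y)=\nu(x)+\kappa\nu(y)$, with $\kappa>0$. Then $\nu$ vanishes near $1$.*

*Proof.* We may assume that $\nu$ has integer values. The map $S(x)=x\cdot x$ fixes $1$ and multiplies $\nu$ by $1+\kappa$. Suppose that the claim fails. We choose inductively elements $a_j$ with $\nu(a_j)\ne0$, and exponents $k_j$ with
$$K_j=\kappa(1+\kappa)^{k_j}\ge|\nu(a_j)|+2 .$$
Put $F_j(x)=a_j\cdot S^{k_j}(x)$. Since $F_j(1)=a_j$, we can take $a_j$ so close to $1$ that, for all $i<j$, the points $F_i\cdots F_j(1)$ and $F_i\cdots F_{j-1}(1)$ have distance at most $2^{-j}$ in a complete metric.

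The limits $x_i=\lim_jF_i\cdots F_j(1)$ exist and satisfy $x_i=F_i(x_{i+1})$. Hence the integers $\ell_i=\nu(x_i)$ satisfy
$$\ell_i=\nu(a_i)+K_i\ell_{i+1}.$$
No two consecutive $\ell_i$ vanish, and $\ell_{i+1}\ne0$ implies $|\ell_i|\ge2|\ell_{i+1}|$. So all $\ell_i$ are nonzero and $|\ell_0|\geq2^i$ for every $i$. This is a contradiction. $\Box$

For the rest of this section, $\varphi:\partial X_1\to\partial X_2$ is as in Theorem I. Every apartment is $\varphi$-regular, so $\varphi$ respects the constructions 1.4 and 1.5. On $\Omega_a\subseteq\partial X_1$ we therefore have two functions satisfying 2.3. One is the function $\nu_1$ belonging to $X_1$. The other, $\nu_2$, is pulled back from $X_2$.

**3.2 Proposition** *There is a unique $\lambda\ge0$ with $\nu_2=\lambda\nu_1$.*

*Proof.* Since $X_2$ is simplicial, $\nu_2$ takes its values in a discrete group. By 2.4 and 3.1 it vanishes near $1$. The three chambers $0,\infty,1$ were arbitrary. So we have shown:

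$(*)$ For distinct $c,d\in\operatorname{Res}(a)$, the median of $\varphi c,\varphi d,\varphi y$ is a locally constant function of $y\in\operatorname{Res}(a)-\{c,d\}$.

Let $G$ be the group generated by the $g_y$. For $i=1,2$, the formula $\chi_i(g)=\nu_i(gx)-\nu_i(x)$ defines a homomorphism $G\to\mathbb R$ which does not depend on $x$. We have $\chi_i(g_y)=\kappa\nu_i(y)$, and $\chi_1\ne0$ by (P5).

Suppose that $\chi_1(g)>0>\chi_2(g)$. Then $g^k1\to0$ in $\operatorname{Res}(a)$, while $\varphi(g^k1)\to\varphi\infty$ in $\operatorname{Res}(\varphi a)$. So the median of $\varphi\infty,\varphi1,\varphi(g^k1)$ is unbounded. This contradicts $(*)$ at $y=0$.

Thus the image of $(\chi_1,\chi_2)$ is a subgroup of $\mathbb R^2$ which misses an open quadrant. A subgroup containing two independent vectors meets every open cone, so the image lies on a line. This line has finite slope $\lambda\ge0$. $\Box$

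For an affine apartment $A\subseteq X_1$, let $A^\varphi\subseteq X_2$ be the affine apartment with boundary $\varphi(\partial A)$. Let $L$ be the linear isometry between their translation spaces which induces $\varphi$ on $\partial A$.

**3.3 Lemma** *There is a unique affine map $f_A:A\to A^\varphi$, with linear part $\lambda_AL$ for some $\lambda_A\geq0$, such that $f_A(M_y)\subseteq M_{\varphi y}$ for all panels $a\in\partial A$ and all $y\in\Omega_a$.*

*Proof.* Let $a_1,\dots,a_n$ be the panels of a chamber of $\partial A$, and choose $y_i\in\Omega_{a_i}$. By 3.2, $\varphi$ multiplies the signed distances between the walls $M_y$, for $y\in\Omega_{a_i}$, by a constant $\lambda_i$. By the first formula in 2.3, $\lambda_i=\lambda_j$ whenever the types of $a_i$ and $a_j$ are joined. As the diagram is connected, the $\lambda_i$ have a common value $\lambda_A$.

Let $f_A$ have linear part $\lambda_AL$ and send the point $\bigcap M_{y_i}$ to the point $\bigcap M_{\varphi y_i}$. It has the required property for $a_1,\dots,a_n$, and $f_Ar_{y_i}=r_{\varphi y_i}f_A$. By 2.2, the set of panels with the required property is invariant under all $s_{a_i}$. So it consists of all panels of $\partial A$.

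For uniqueness, note that the thick points are intersections of walls $M_y$, and that they span $A$. $\Box$

**3.4 Theorem** *The maps $f_A$ fit together to a map $f:X_1\to X_2$ which multiplies all distances by a constant $\lambda\ge0$. The conclusions of Theorem I hold.*

*Proof.* Suppose first that $\partial A\cap\partial A'$ is a root. By (P2), $A\cap A'$ is a half space. Let $M$ be its boundary wall, and let $M^\varphi$ be the boundary wall of $A^\varphi\cap A'^\varphi$. Both $f_A$ and $f_{A'}$ send $M$ into $M^\varphi$.

Choose a chamber of the root whose panel $a_1$ lies in the wall of the root. For its other panels $a_2,\dots,a_n$, the sets $\Omega_{a_i}$ and the relevant medians are the same for $A$ as for $A'$. Hence $\lambda_A=\lambda_{A'}$. For $i\ge2$ choose $y_i\in\Omega_{a_i}$, with median $t_i$, and let $t_i^\varphi$ be the median of $\varphi y_i$. Let $o\in M$ be the point with $p_{a_i}(o)=t_i$ for all $i\ge2$. Both maps send $o$ to the point of $M^\varphi$ with projections $t_i^\varphi$. Both send a ray $[o,\xi)\subseteq A\cap A'$ into $[f_A(o),\varphi\xi)$, with speed $\lambda_A$. So they agree on $A\cap A'$.

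Now let $x\in A\cap A'$ for arbitrary $A,A'$. By (P3) and 1.3, applied to $\pi_x$, we can join $A$ to $A'$ by apartments through $x$ such that consecutive ones meet in half spaces. Hence $f_A(x)=f_{A'}(x)$ and $\lambda_A=\lambda_{A'}$. Any two points lie in an apartment, so $f$ is well defined and multiplies distances by a constant $\lambda$.

If $\lambda=0$, then all $A^\varphi$ contain the point $f(X_1)$. If $\lambda>0$, then $f$ is a homothetic embedding inducing $\varphi$. Any such embedding sends $M_y$ to $M_{\varphi y}$, since these walls are intersections of apartments. So it equals $f$, by 3.3.

Finally, let $\varphi$ be onto. No point lies in all apartments of $X_2$, so $\lambda>0$. Every apartment of $X_2$ is then of the form $A^\varphi=f(A)$, so $f$ is onto. $\Box$

## 4 Finite quotients

**4.1 Ultrapowers** Let $X$ be a Euclidean building and let $D$ be an ultrafilter on an arbitrary set. We allow $D$ to be principal, in which case $X_D=X$. The ultrapower
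$$\Delta=(\partial X)_D$$
is a thick spherical building. For a panel $a$ of $\Delta$ and a point $x\in X_D$, we define $T_a$, $p_a$, $X_x$ and $\pi_x$ as ultraproducts. A projectivity of $\Delta$ is represented by a family of projectivities of $\partial X$. By Łoś's theorem, 2.1, 2.2 and 2.3 remain valid, with nonstandard trees and nonstandard affine apartments.

If $X$ is locally finite, then panels of the same type have the same size. The residues at the vertices of $X$ thus have bounded size, and those of $X_D$ are finite.

The next lemma concerns ordinary trees. Recall that an isometry of a tree either fixes a point or is hyperbolic.

**4.2 Lemma** *Let $h_1,h_2,h_3$ be hyperbolic isometries of a tree whose axes are the three lines joining three ends. For every isometry $g$, one of the seven isometries $g$, $gh_i^{\pm1}$ is hyperbolic.*

*Proof.* Suppose that all seven have fixed points. Let $h$ be one of the $h_i^{\pm1}$, and let $F$ and $F'$ be the fixed subtrees of $g$ and $gh$. These are disjoint. Let $[p,p']$ be the bridge between them, with $p\in F$.

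We have $hp'=g^{-1}p'$. The path through $p',p,hp',hp$ does not backtrack, because the only point of the bridge fixed by $g$ is $p$, and the only one fixed by $gh$ is $p'$. Hence the axis of $h$ contains $[p',p]\cup[p,g^{-1}p']$. It meets $F$ only in $p$, and $g$ sends its forward direction at $p$ to its backward direction. Using both $h$ and $h^{-1}$, we see that $g$ interchanges these two directions.

Since $F$ is convex and meets each of the three axes in a single point, this point is the center of the tripod in all three cases. So $g$ interchanges any two of three directions, which is absurd. $\Box$

**4.3 Proposition** *Let $\psi:\Delta\to B$ be an epimorphism onto a finite thick building, and let $a$ be a panel of $\Delta$. All triples in $\operatorname{Res}(a)$ with three distinct images have the same median $t_a\in T_a$.*

*Proof.* Any two such triples are connected by changing one entry at a time. So let $0,\infty,1$ be such a triple, and let $\psi y\ne\psi0,\psi\infty$. We choose a regular apartment $\Sigma$ containing $0$ and $\infty$, and we choose $1'$ with $\psi1'\notin\psi\Sigma$. We have to show that $\nu(y)=0$. Suppose that it is not.

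Let $H$ be as in 1.6. By 1.4 we have $g_y\in H$, and by 2.3 this element is hyperbolic with axis $(0,\infty)$. As $B$ is finite, a positive power $h_1$ of $g_y$ satisfies $\bar h_1=\mathrm{id}$. By 1.6 there are conjugates $h_2,h_3$ of $h_1$ in $H$ with axes $(0,1)$ and $(1,\infty)$.

By 1.6 again, $H$ is transitive on the finite set $\operatorname{Res}(\psi a)$. By Jordan's theorem there is $g\in H$ such that $\bar g$ has no fixed point. The seven projectivities $g$, $gh_i^{\pm1}$ all induce $\bar g$. So none of them fixes a chamber of $\operatorname{Res}(a)$.

On the other hand, we may apply 4.2 to representatives. One of the seven is then represented $D$-almost everywhere by hyperbolic isometries. These fix ends, and all ends are chambers by (P1). So this projectivity fixes a chamber, a contradiction. $\Box$

**4.4 Theorem** *Every epimorphism $\psi:\Delta\to B$ onto a finite thick building factors through $\pi_x$ for some thick point $x\in X_D$. If $X$ is locally finite, then the induced map $X_x\to B$ is an isomorphism, and $x$ is unique.*

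*Proof.* We first construct $x$. Let $\Sigma=\partial A$ be $\psi$-regular. For a panel $a\in\Sigma$, put $M_a=A\cap p_a^{-1}(t_a)$. This is $M_y$ for each $y\in\Omega_a$ with $\psi y\notin\psi\Sigma$. By 1.4 and 2.2, the reflection in $M_e$ sends $M_a$ to $M_{s_ea}$, if $a$ and $e$ lie in different walls.

Let $x_\Sigma$ be the common point of the $n$ walls $M_e$ belonging to the panels of one chamber. The reflections in these walls fix $x_\Sigma$, so all walls $M_a$ contain it. Thus $p_a(x_\Sigma)=t_a$ for all panels $a\in\Sigma$. The conditions for the panels of any one chamber determine $x_\Sigma$ within $A$.

Suppose that $\Sigma'=\partial A'$ is regular and has a root in common with $\Sigma$. Let $a$ be a panel in the wall of this root. The point $t_a$ lies on both lines $p_a(A)$ and $p_a(A')$, so $M_a\subseteq A'$ by (P2). Hence $x_\Sigma\in A'$, and comparison at a common chamber gives $x_\Sigma=x_{\Sigma'}$.

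By 1.3 we obtain one point $x$ which lies in all $\psi$-regular apartments and satisfies $p_a(x)=t_a$ for all panels $a$. By (P3), $x$ is thick, and:

$(*)$ Adjacent chambers with the same image under $\pi_x$ have the same image under $\psi$.

Now let $c,d$ be any chambers with $\pi_xc=\pi_xd$. Choose $c_0=d_0$ with $\pi_xc_0$ opposite $\pi_xc$. Let $c_0,\dots,c_k=c$ and $d_0,\dots,d_k=d$ be minimal galleries of the same type. Then $\pi_xc_i=\pi_xd_i$ for all $i$. We show by induction that $\psi c_i=\psi d_i$.

Assume this for $i$. The panels $a=c_i\cap c_{i+1}$ and $a'=d_i\cap d_{i+1}$ have the same image under $\psi$, and also under $\pi_x$. Choose $b$ with $\psi b$ opposite $\psi a$. Then $a$ and $b$ lie in a $\psi$-regular apartment, so $\pi_xb$ is opposite $\pi_xa$. By (M1), the chambers $[b;a]c_{i+1}$ and $[b;a']d_{i+1}$ have the same image under $\pi_x$. By $(*)$ they have the same image under $\psi$. By (M1) again, $\psi c_{i+1}=\psi d_{i+1}$. Thus $\psi$ factors through $\pi_x$.

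Let $X$ be locally finite. An epimorphism between finite thick generalized $m$-gons, with $m\ge3$, is an isomorphism, by the theorem of Skornjakov, Hughes and Pasini; see [TT, Thm. 1.1]. Every panel lies in an irreducible residue of rank two. So $X_x\to B$ is injective on panels, and is an isomorphism by (M2). By (P3) and (P5), a vertex $x$ is determined by the fibers of $\pi_x$. $\Box$

For principal $D$, this is Theorem II.

## 5 Asymptotic cones

From now on $X$ is locally finite, and the ultrafilters defining ultralimits are countably incomplete. This includes all nonprincipal ultrafilters on countable sets.

**5.1 Ultralimits** Let $p\in X_D$ be a vertex and let $r\ge1$ be a nonstandard real. By [KW, 5.6], the ultralimit $C=C(X_D,p,r)$ is a metrically complete Euclidean building, and each of its affine apartments is the image of a nonstandard one. (The index set in [KW] is countable. The proof uses only Łoś's theorem and $\omega_1$-saturation, and these hold for all countably incomplete ultrafilters.)

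Sending $p$-based nonstandard Weyl simplices to their images gives an epimorphism
$$\Pi:\Delta\to\partial C .$$
By [KW, 4.10], it does not change if $p$ is replaced by another point which has an image in $C$. We need two cases.

If $r=1$, then $C$ is the connected component $Y$ of $p$ in the simplicial complex $X_D$, and we write $\Pi_Y$ for $\Pi$. This component is a locally finite building, and each of its balls is isomorphic to a ball in $X$. If $p$ is constant, then $Y=X$. If $X$ is cocompact, then $Y\cong X$. For a vertex $x\in Y$, the map $\pi_x$ on $\Delta$ is the composite of $\Pi_Y$ and the map $\pi_x$ on $\partial Y$. The maps $\pi_x$, for thick $x\in Y$, separate the chambers of $\partial Y$, since every apartment contains a thick point.

If $r$ is infinite, then $C$ is an asymptotic cone. For $z\in C$, the *halo* $X^z$ is the subcomplex of $X_D$ spanned by the vertices with image $z$. It is a nonempty union of components. We put $\sigma_z=\pi_z\circ\Pi:\Delta\to C_z$.

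**5.2 Lemma** *Let $r$ be infinite and let $z\in C$.*

*(i) For every vertex $x\in X^z$, the map $\pi_x$ factors through $\sigma_z$. Hence $z$ is thick, and $\Pi_Y$ factors through $\sigma_z$ for every component $Y$ of $X^z$.*

*(ii) If $x\in X_D$ is thick and $\pi_x$ factors through $\sigma_z$, then $x\in X^z$.*

*Proof.* (i) Suppose that $\pi_xc\ne\pi_xd$. By (P4) and the CAT(0) inequality, the points at distance $t$ from $x$ on the two central rays are at least $2t\sin(\theta_0/2)$ apart. This estimate passes to $C$, so $\sigma_zc\ne\sigma_zd$. Taking $x$ thick, we see that $C_z$ maps onto a thick building and is therefore thick.

(ii) Let $q\in X^z$, and suppose that $x\notin X^z$. An apartment containing $x$ and $q$ has a panel $a$ with $d(p_ax,p_aq)\ge\varepsilon r$, for some real $\varepsilon>0$. Since $p_ax$ is a branch point, we can choose $c,d\in\operatorname{Res}(a)$ in distinct directions at $p_ax$, neither of which points to $p_aq$. Then $\pi_xc\ne\pi_xd$. By (P2), the $q$-based Weyl chambers representing $c$ and $d$ agree in the ball of radius $\varepsilon r$ around $q$. So $\sigma_zc=\sigma_zd$, a contradiction. $\Box$

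**5.3 Proposition** *Let $Y'$ be a locally finite building and let $\Psi:\Delta\to\partial Y'$ be an epimorphism. Then there are a component $Y$ of $X_D$ and an isomorphism $f:Y\to Y'$ with $\Psi=\partial f\circ\Pi_Y$.*

*Proof.* For each thick $y\in Y'$, Theorem 4.4 gives a thick vertex $j(y)\in X_D$ such that $\pi_{j(y)}$ and $\pi_y\Psi$ have the same fibers.

Let $a$ be a panel of $\Delta$ and let $v$ be a vertex of $T_{\Psi a}$. Choose a thick $y$ with $p_{\Psi a}(y)=v$, and put $j_a(v)=p_a(j(y))$. By (P3), the directions at $j_a(v)$ are the $\Psi$-preimages of the directions at $v$. This property determines $j_a(v)$.

In a simplicial tree with valences at least $3$, the neighbor of a vertex in a direction $E$ is the only vertex at which the complement of $E$ is a direction. Hence $j_a$ maps the neighbors of $v$ onto the neighbors of $j_a(v)$. So the image of $j_a$ is a whole component of the nonstandard tree $T_a$.

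Let $y,y'\in Y'$ be thick. Take an apartment containing both, and lift its boundary to an apartment $\partial A$ of $\Delta$. By (P3), $A$ contains $j(y)$ and $j(y')$. Their images under $p_a$ have finite distance for all panels $a\in\partial A$, so $d(j(y),j(y'))$ is finite. Thus the image of $j$ lies in one component $Y$.

If $\Pi_Yc=\Pi_Yd$, then $\pi_y\Psi c=\pi_y\Psi d$ for all thick $y\in Y'$, whence $\Psi c=\Psi d$. Therefore $\Psi=\varphi\circ\Pi_Y$ for an epimorphism $\varphi:\partial Y\to\partial Y'$.

Conversely, suppose that $c,d\in\operatorname{Res}(a)$ and $\Psi c=\Psi d$. Then $c$ and $d$ lie in the same direction at every vertex in the image of $j_a$. This image contains $p_a(x)$ for all thick $x\in Y$. By (P3), $\Pi_Yc=\Pi_Yd$. So $\varphi$ is injective on panels, and it is an isomorphism by (M2).

By Theorem I, $\varphi$ is induced by a homothety. This homothety preserves the thick walls, and hence is simplicial. $\Box$

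**5.4 Theorem** *Let $C$ and $C'$ be asymptotic cones of locally finite buildings $X$ and $X'$, with arbitrary base points. Let $\theta:C_z\to C'_{z'}$ be an isomorphism of residues. Then there is a unique isomorphism of halos*
$$\hat\theta:X^z\to X'^{z'}$$
*such that $\theta$ induces an isomorphism $X_v\to X'_{\hat\theta v}$ for every vertex $v\in X^z$.*

*Proof.* Let $Y'$ be a component of $X'^{z'}$. By 5.2 (i) we have an epimorphism
$$\Delta\xrightarrow{\ \sigma_z\ }C_z\xrightarrow{\ \theta\ }C'_{z'}\longrightarrow\partial Y' .$$
By 5.3 it is induced by an isomorphism $Y\to Y'$, where $Y$ is a component of $X_D$. This isomorphism has the required property at all vertices. By 5.2 (ii), $Y\subseteq X^z$.

A vertex $v$ is determined by the fibers of $\pi_v$. This gives uniqueness. It also shows that the same construction for $\theta^{-1}$ yields the inverse maps, so the isomorphisms between components combine to an isomorphism of halos. $\Box$

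**5.5 Homeomorphisms** Consider a homeomorphism between irreducible Euclidean buildings of dimension at least two. There is a homothety which sends every apartment to the same apartment as this homeomorphism does [KL, §6], [Kr, Thm. C]. In our cones every point is thick, and so is an intersection of apartments. Hence every homeomorphism between them is a homothety. In particular, it induces isomorphisms of residues.

**5.6 Corollary** *Let $X_1$ and $X_2$ be locally finite. Suppose that they have homeomorphic asymptotic cones with constant base points, or that $\partial X_1$ and $\partial X_2$ are elementarily equivalent. Then each of the two buildings is isomorphic to a component of an ultrapower of the other. In particular, Theorem III holds.*

*Proof.* In the first case, $X_2$ is a component of the halo of the base point of its cone, and we apply 5.5 and 5.4. In the second case, the Keisler–Shelah theorem [CK, 6.1.15] gives an isomorphism $(\partial X_1)_D\to(\partial X_2)_D$. Passing to a further ultrapower, we may assume that $D$ is countably incomplete. We compose with $\Pi_{X_2}$ and apply 5.3. The hypotheses are symmetric, and Theorem III follows from 5.1. $\Box$

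## 6 Groups

The homeomorphism in Theorem IV need not be represented by maps from $\Gamma$ to $X$. We get around this with the following form of the definability theorems of Beth and Svenonius.

**6.1 Lemma** *Let $\mathcal M$ be a first-order structure, and let $P,Q$ be arbitrary sets of $k$-tuples in $\mathcal M$. Suppose that, for every ultrafilter $U$, no automorphism of $\mathcal M_U$ sends an element of $P_U$ to an element of $Q_U$. Then some definable set contains $P$ and is disjoint from $Q$.*

*Proof.* Suppose that there is no such set. Then for each finite set of formulas there are tuples in $P$ and in $Q$ which agree on all of these formulas. So in some ultrapower there are $a\in P_U$ and $b\in Q_U$ of the same type. By the Keisler–Shelah theorem, a further ultrapower has an automorphism sending $a$ to $b$. An iterated ultrapower is an ultrapower, so this contradicts the hypothesis. $\Box$

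**6.2 The setting** Let $\Gamma$ be finitely generated, with word length $|\cdot|$. Suppose that
$$F:Z=C(\Gamma_D,1,r)\longrightarrow C=C(X_E,p,s)$$
is a homeomorphism of asymptotic cones, where $p$ is constant. Let $\Gamma^1$ be the group of all $\gamma\in\Gamma_D$ for which $|\gamma|/r$ is finite. Let $X^1$ be the union of all halos of $C$. Let $\mathcal M$ be the $D$-ultrapower of the structure $(\Gamma,\cdot,|\cdot|,\mathbb R,+,\le)$, with $r$ added as a constant.

By 5.5, $F$ carries every isometry of $Z$ to a homothety of $C$. The ratio is $1$, since otherwise the homothety or its inverse would have an attracting fixed point, and an isometry of $Z$ cannot have one. By 5.4, the isometry group of $Z$ therefore acts on the complex $X^1$. In particular, $\Gamma^1$ acts on $X^1$.

This action preserves the relation
$$J(v;v_1,\dots,v_{2n+2}):\quad\text{every affine apartment containing all }v_i\text{ contains }v.$$
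Indeed, the nonstandard apartments meeting $X^1$ project onto the apartments of $\partial C$. By (P3) and 5.2, such an apartment contains $v$ if and only if the induced map $\partial C\to X_v$ is injective on its image.

Since $\Gamma^1$ is transitive on $Z$ and isometric on both cones, $F$ and $F^{-1}$ are uniformly continuous. Both cones are geodesic, so these maps are also large-scale Lipschitz.

For an ultrafilter $U$, form the cones $Z^U$ and $C^U$ from $(\Gamma_D)_U$ and $(X_E)_U$, with the same base points and scaling factors. These are the metric ultrapowers of $Z$ and $C$. So $F$ extends to a homeomorphism $Z^U\to C^U$, and the previous paragraphs apply to it. Every automorphism of $\mathcal M_U$ induces an isometry of $Z^U$.

**6.3 Codes** Let $\Theta$ denote the vector distance [KW, 4.6]. Fix a vector $\zeta$ on the central ray of the model Weyl chamber, at distance more than $2$ from the walls. Let $\ell$ bound the number of apartments in the residues at the vertices of $X$.

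Let $v\in X^1$ be a vertex with image $\bar v\in C$, and let $u\in C$ satisfy $\|\Theta(\bar v,u)-\zeta\|\le2$. Then $u$ determines a chamber of $C_{\bar v}$, and by 5.2 a chamber $\pi_v(u)$ of $X_v$. For every preimage $\hat u\in X^1$ of $u$, the direction of $[v,\hat u]$ is interior to $\pi_v(u)$.

Let $k\in\{1,2\}$. A *$k$-code* for $v$ is a tuple $(\gamma_1,\dots,\gamma_{2\ell})$ in $\Gamma^1$ whose images $u_i\in C$ satisfy the following conditions.

**(C1)** $\|\Theta(\bar v,u_i)-\zeta\|\le k$ for all $i$.

**(C2)** The chambers $\pi_v(u_{2i-1})$ and $\pi_v(u_{2i})$ are opposite for $i=1,\dots,\ell$, and the $\ell$ apartments of $X_v$ which they span have no common vertex.

Every vertex has a $1$-code. This is because $F$ is onto and, by (P5), the apartments of $X_v$ have no common vertex.

A tuple is a code for at most one vertex. To see this, choose affine apartments $A_i$ containing $\hat u_{2i-1}$ and $\hat u_{2i}$. By (C2), each half space of an apartment through $v$ which contains these two points contains a neighborhood of $v$. Apartments intersect in intersections of half spaces. So $A_i$ contains $v$ and induces the $i$-th apartment in (C2). If the tuple also coded $v'\ne v$, then $[v,v']$ would lie in all $A_i$, contrary to (C2).

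By 5.4, isometries of $Z$ send codes for $v$ to codes for the image of $v$. By 6.2 there is a natural number $N_0$ such that all entries of all $2$-codes for vertices in one halo are within $N_0r$ of each other.

**6.4 Lemma** *Let $N\ge N_0$ be a natural number. There is a $\Gamma_D$-invariant set $P$ of $2\ell$-tuples of diameter at most $Nr$, definable in $\mathcal M$, whose part in $\Gamma^1$ contains all $1$-codes and consists of $2$-codes.*

*There are also $\Gamma_D$-invariant definable relations on $P$ with the following properties. They hold only for arguments of total diameter at most $Nr$. For such arguments in $\Gamma^1$, they say that the coded vertices are equal, are adjacent, or satisfy $J$, respectively.*

*Proof.* It suffices to treat tuples with first entry $1$ and diameter at most $Nr$, and then to extend by left translation.

By Łoś's theorem and 6.3, a $U$-family of such $k$-codes for vertices $v_j$ represents a $k$-code in $C^U$ for the vertex $(v_j)$. Conversely, a $1$-code in $C^U$ is represented $U$-almost everywhere by $2$-codes. An automorphism of $\mathcal M_U$ preserves the $1$-codes in $C^U$. Hence 6.1 gives a definable set separating the $1$-codes from the tuples which are not $2$-codes.

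By 6.2, an automorphism of $\mathcal M_U$ also preserves equality, adjacency and $J$ among the coded vertices. These are first-order relations in $X$, so they commute with ultrapowers. For each of them, 6.1 separates the lists of $2$-codes for which it holds from those for which it fails. $\Box$

**6.5 Proposition** *The group $\Gamma$ acts properly and cocompactly on a connected flag complex $Y$ whose balls of radius two are isomorphic to balls in $X$. If $\Gamma$ is finitely presented, then $Y$ can be chosen simply connected.*

*Proof.* We call the maximal simplices of $X_E$ *alcoves*. A *position* of an alcove is the first entry of a code in $P$ for one of its vertices. For alcoves $b,c,c'$ we write $c'\le_bc$ if every apartment containing $b$ and $c$ contains $c'$. This is expressed by $J$. It means that $c'$ lies on a minimal gallery from $b$ to $c$.

Since $F^{\pm1}$ are large-scale Lipschitz, we can choose constants as follows. Let $N_1$ be such that, if $b$ and $c$ have positions within $N_0r$, then the positions of all $c'\le_bc$ are within $N_1r$ of those of $b$. Put $N_2=10(N_0+N_1)$. Choose $N$ so large that, if $b$ and $c$ have positions within $N_2r$, then 6.4 describes $\le_b$ correctly on all alcoves $c'\le_bc$ and on the stars of their vertices.

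The relations of 6.4 then satisfy the distance bounds $N_0r$ and $N_1r$ for positions of adjacent and of intermediate alcoves, and also the following statements.

**(Y1)** The relation "equal" is an equivalence relation on $P\neq\varnothing$. Its classes, with the relation "adjacent", span a flag complex whose balls of radius two are isomorphic to balls in $X$.

**(Y2)** If $b$ and $c$ have positions within $N_2r$, then $c\le_bc$, and $\le_b$ is a partial order on the set of alcoves $c'\le_bc$. This set is closed under going down. Each of its elements other than $b$ is adjacent to a smaller one.

**(Y3)** The star of any vertex of such an alcove $c'$ contains an alcove to which all alcoves of the star are joined by $\le_b$-descending galleries inside the star.

To verify these statements, translate the configuration into $\Gamma^1$, where they become facts about $X^1$. In particular, (Y3) is the gate property of residues.

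All of the statements are first-order, since stars and balls of radius two have bounded size. By Łoś's theorem they hold in $\Gamma$ itself, with $r$ replaced by a real number, which we may take as large as we please. We denote this number again by $r$. Let $Y$ be the resulting complex. The action of $\Gamma$ on $Y$ is cocompact because codes have bounded diameter. It is proper because equivalent codes are at bounded distance.

The sets in (Y2) are now finite. So $c$ is joined to $b$ by a descending gallery. Fix an alcove $b$ with position $1$. For each generator $t$, choose a descending gallery from $tb$ to $b$. This defines an equivariant map $\rho$ from the Cayley graph to $Y$. An alcove with position $\gamma$ is joined to $\gamma b$ by a descending gallery. Hence $Y$ is connected.

In the situation of (Y2), all descending galleries from $c$ to $b$ are homotopic. We see this by the usual induction on the number of alcoves below $c$. Given two such galleries, their second terms have a vertex in common with $c$, because $n\ge2$. By (Y3), both second terms descend to the same alcove within the contractible star of this vertex, and the induction hypothesis applies. Using (Y3) once more for adjacent alcoves, we obtain:

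$(*)$ A closed gallery whose alcoves have positions within $N_2r$ of one element of $\Gamma$ is null-homotopic.

Suppose now that $\Gamma$ is finitely presented, and take $r$ larger than the lengths of the defining relators. By $(*)$, $\rho$ sends all loops to null-homotopic loops.

Every loop in $Y$ is homotopic to a closed gallery $c_0,\dots,c_k$. Choose positions $\gamma_i$ of the $c_i$. Join $c_i$ to $\gamma_ib$ by a descending gallery, and join $\gamma_i$ to $\gamma_{i+1}$ by a geodesic in the Cayley graph. The $\rho$-image of this geodesic, the two descending galleries and the step from $c_i$ to $c_{i+1}$ form a closed gallery to which $(*)$ applies. So our loop is homotopic to the $\rho$-image of a loop, and $Y$ is simply connected. $\Box$

We can now prove Theorem IV.

**6.6 Theorem** *In the setting of 6.2, suppose that $\Gamma$ is finitely presented or that $\dim X=2$. Then $\Gamma$ acts properly and cocompactly on $X$.*

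*Proof.* Let $Y$ be as in 6.5, and let $\tilde Y$ be its universal cover. The local type functions combine to a type function on $\tilde Y$. It has the same affine diagram as $X$, and all of its proper residues are buildings. By Tits' local characterization [Ti1], a simply connected complex with these properties is a building. Thus $\tilde Y$ is a locally finite Euclidean building.

If $\Gamma$ is finitely presented, we may assume that $Y=\tilde Y$. Otherwise $\dim X=2$. The lifts of the elements of $\Gamma$ form an extension of $\Gamma$ by $\pi_1Y$, which acts properly and cocompactly on $\tilde Y$. By [LW, Thm. 1], a normal subgroup of a group acting properly and cocompactly on an irreducible two-dimensional Euclidean building either acts trivially or has finite index. As $\Gamma$ is infinite, $\pi_1Y$ acts trivially on $\tilde Y$. So again $Y=\tilde Y$.

Thus $Y$ is a cocompact building which is quasi-isometric to $\Gamma$. It has an asymptotic cone homeomorphic to $Z$, and hence to $C$. By Theorem III, $Y\cong X$. $\Box$

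In dimension at least three and without finite presentability, this argument shows that $\Gamma$ is a quotient of a group acting properly and cocompactly on a locally finite building. We do not claim more in that case.
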